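\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Zb}{\bar Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\can}{\mathfrak c}
\newcommand{\ip}[1]{\langle #1\rangle}

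\title{Tight Beltrami fields and positive Ricci curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\alpha$ be a unit 1-form on a closed Riemannian 3-manifold of positive Ricci curvature, with $\ast d\alpha=\mu\alpha$ for a constant $\mu>0$. We prove that $\ker\alpha$ is universally tight if the Ricci curvature is pointwise strictly $\frac1{12}$-pinched. The same holds with no pinching if the Ricci curvature of the Reeb field is constant, or is at least $\mu^2/6$. No symmetry is assumed, and the sectional curvature may change sign. The proof uses Seiberg--Witten Floer cohomology and a sharp eigenvalue estimate: whenever the Ricci curvature is positive, $\alpha$ is a principal curl eigenform of a canonically associated metric.
\end{abstract}
\begin{center}
\small {\bf keywords}: tight contact structures, Beltrami fields, compatible metrics, Ricci curvature, sphere theorems, Seiberg--Witten equations.
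\end{center}

\section{Introduction.}\label{sec:1}

A \emph{contact form} on an oriented 3-manifold $M$ is a 1-form $\alpha$ with $\alpha\wedge d\alpha>0$. The contact structure $\xi=\ker\alpha$ is \emph{overtwisted} if some embedded disk is tangent to $\xi$ along its whole boundary. Otherwise it is \emph{tight}, and it is \emph{universally tight} if its lift to the universal cover is tight. By Eliashberg's theorems \cite{El89,El92}, $S^3$ carries infinitely many overtwisted structures and only one tight structure, the standard one $\xi_{\rm std}$.

Chern and Hamilton \cite{CH} observed that every contact form admits a Riemannian metric in which
\begin{equation}\label{eq:compatible}
|\alpha|=1,\qquad \ast\,d\alpha=\mu\,\alpha,\qquad \mu=\text{const}>0 .
\end{equation}
Such metrics are called \emph{compatible}. The Reeb field $R$ of $\alpha$ is then a Beltrami field of unit length. Komendarczyk \cite{Kom} asked which conditions on curvature, volume and eigenvalues force $\xi$ to be tight, and found such conditions for $S^1$-invariant forms. Without symmetry, Etnyre, Komendarczyk and Massot \cite{EKM} proved a \emph{contact sphere theorem}: if a compatible metric on a closed manifold has $\frac49$-pinched positive sectional curvature, then the universal cover is $(S^3,\xi_{\rm std})$. Ge and Huang \cite{GH} lowered the constant to $\frac14$. The condition $|\alpha|=1$ is essential, since the round sphere has overtwisted curl eigenforms \cite{PS2}.

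In dimension three the natural hypothesis for a sphere theorem is the one in Hamilton's theorem \cite{Ham}. This leads to the following conjecture, stated in \cite[Conjecture 1.5]{Hoz}.
\begin{itemize}
\item[] If a closed contact 3-manifold has a compatible metric of positive Ricci curvature, then its universal cover is $(S^3,\xi_{\rm std})$.
\end{itemize}
The proofs in \cite{EKM,GH} rest on convexity, which the Ricci curvature does not control. We take a different route and prove the conjecture under \emph{any one} of the following additional assumptions (Theorem \ref{th:main2} and its corollaries in Section \ref{sec:7}):
\begin{itemize}
\item[(i)] at each point, the least eigenvalue of $\Ric$ exceeds $\frac1{12}$ of the greatest;
\item[(ii)] $\Ric(R,R)\geq\mu^2/6$, which is one third of its value on the round sphere;
\item[(iii)] $\Ric(R,R)$ is constant;
\item[(iv)] $R$ is everywhere an eigenvector of $\Ric$.
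\end{itemize}
Each assumption allows sectional curvatures of both signs. The pinching condition we obtain is weaker than (i), and also contains the theorems of \cite{EKM,GH}. We do not prove the conjecture in full. Section \ref{sec:7} says what is missing.

The proof has two parts. The first (Section \ref{sec:3}) uses only $\Ric>0$. It shows that $\alpha$ has the least positive curl eigenvalue of a second metric, built from $\nabla R$. This bounds the helicity of every divergence free field by a weighted energy. In the second part (Sections \ref{sec:4} and \ref{sec:5}) the helicity appears as the Chern--Simons term of a Seiberg--Witten functional. We deform Taubes's functional \cite{T07} until its Floer complex can be written down, and show that the canonical solution has strictly extremal action throughout the deformation. Hence the contact invariant is nonzero.

The perturbed equations and their canonical solution are due to Taubes, and our integral identity is modelled on his uniqueness argument for symplectic 4-manifolds \cite{T94}. Monopole equations were related to the Webster curvature, in the case of vanishing torsion, by Cheng and Chiu \cite{CC}. The idea that principal curl eigenfields should be tight comes from Etnyre and Ghrist \cite{EG}, although it fails for general metrics \cite{GK}. For Sasakian metrics, the question of when the Reeb field is a principal eigenfield was studied by Peralta-Salas and Slobodeanu \cite{PS1}.

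\section{Compatible metrics and their curvature.}\label{sec:2}

Throughout, $M$ is a closed connected oriented 3-manifold and $(\alpha,g)$ is a smooth pair satisfying \eqref{eq:compatible}. After scaling $\alpha$ and $g$ we assume $\mu=2$, unless $\mu$ is displayed. We identify vectors and covectors by $g$, and integrals of functions are over $M$ with the volume form of $g$. The formulas in this section are standard (cf.\ \cite{Blair}). We derive them to fix signs.

The field $R$ is geodesic and divergence free, and $\curl R=2R$. The rotation $Jx=R\times x$ makes $\xi$ a Hermitian line bundle. Using a local orthonormal frame $e_1$, $e_2=Je_1$, we write vectors of $\xi$ as complex numbers. The endomorphism $S=\nabla R$ kills $R$ and preserves $\xi$. On $\xi$ it is traceless, with skew part $J$. Therefore
\begin{equation}\label{eq:S}
Sx=i(x-\tau\bar x),\qquad S^Tx=-i(x+\tau\bar x),\qquad x\in\xi,
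\end{equation}
for a section $\tau$ of $\xi^{\otimes2}$. We put
\[
\lambda=|\tau|,\qquad N=\det(S|_\xi)=1-\lambda^2,
\]
and define a symmetric endomorphism $\Lambda$ of $TM$ by
\begin{equation}\label{eq:Lambda}
\Lambda R=2R,\qquad \Lambda x=JS^Tx=x+\tau\bar x\quad (x\in\xi).
\end{equation}
Its eigenvalues are $2$ and $1\pm\lambda$.

Let $D$ be the connection on $TM$ for which $DR=0$, and which on $\xi$ is the projection of the Levi-Civita connection. Its torsion is
\begin{equation}\label{eq:torsion}
T(e_1,e_2)=2R,\qquad T(R,x)=Sx .
\end{equation}
Define $\kappa$ by requiring that the curvature of $(\xi,D)$ on $(e_1,e_2)$ be $-i\kappa$. For a section $v$ of $\xi^{\otimes k}$ we write
\[
v_0=D_Rv,\qquad Zv=D_{e_1}v-iD_{e_2}v,\qquad \Zb v=D_{e_1}v+iD_{e_2}v .
\]
These are sections of $\xi^{\otimes k}$, $\xi^{\otimes(k-1)}$ and $\xi^{\otimes(k+1)}$. Since $\nabla_RR=0$ and $\dv R=0$, the formal adjoints of $D_R$ and $Z$ are $-D_R$ and $-\Zb$. Finally, let $w$ be the component in $\xi$ of the vector $\Ric(R)$.

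\begin{lemma}\label{lem:curv}
We have
\[
\Ric(R,R)=2N,\qquad w=-iZ\tau,\qquad 2\kappa=\Scal-\Ric(R,R).
\]
If $\Ric>0$, then $\lambda<1$, $\Lambda>0$ and $|w|^2<4N\kappa$.
\end{lemma}
\begin{proof}
Since $\dv R=0$, we have $\Ric(R,X)=\sum_{j=1}^2\ip{(\nabla_{e_j}S)X,e_j}$. For $X=R$ this is $-\tr S^2=2N$. For $X\in\xi$ it gives $w=\sum_j(D_{e_j}S^T)e_j=-iZ\tau$. The Gauss equation reads $\kappa=K(\xi)+N$, and the sectional curvature of $\xi$ is $K(\xi)=\frac12\Scal-\Ric(R,R)$. This proves the third formula. If $\Ric>0$ and $e\in\xi$ is a unit vector parallel to $w$, then $|w|^2<\Ric(R,R)\Ric(e,e)<2N\cdot2\kappa$.
\end{proof}

For a section $b$ of $\xi$ put $\rot b=\ip{D_{e_1}b,e_2}-\ip{D_{e_2}b,e_1}$, so that $Zb=\dv b+i\rot b$. Write $\nabla^\xi u$ for the component in $\xi$ of the gradient of a function $u$. From $\ip{\nabla_xb,R}=-\ip{b,Sx}$ one obtains
\begin{equation}\label{eq:curl}
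\begin{aligned}
\dv(uR+b)&=u_0+\dv b,\\
\curl(uR+b)&=(\rot b+2u)R+J(b_0+S^Tb-\nabla^\xi u).
\end{aligned}
\end{equation}

We will also twist $D$ by a real 1-form $B$, that is, replace it by $D-iB$. This is done only on the sections named $a$ and $b$ below and on their derivatives, never on $\tau$. We keep the notation $a_0$, $Za$, $\Zb a$ for the twisted derivatives, and write $C=\curl B=C^RR+C^\xi$.

\begin{lemma}\label{lem:comm}
For a complex function $a$ and a section $b$ of $\xi$, the twisted derivatives satisfy
\begin{align}
\int |Za|^2-|\Zb a|^2&=\int 4\im(\bar aa_0)+2C^R|a|^2,\label{eq:i1}\\
\int |Zb|^2-|\Zb b|^2&=\int 4\im(\bar bb_0)+2(C^R+\kappa)|b|^2,\label{eq:i2}\\
\int \re\bigl(\overline{b_0}\,\Zb a-\overline{Zb}\,a_0\bigr)&=\int\im\bigl(\bar b(\Zb a+\tau Za)\bigr)+\ip{C^\xi,\bar ab}.\label{eq:i3}
\end{align}
\end{lemma}
\begin{proof}
The skew part of the second covariant derivative is the curvature minus the derivative along the torsion. By \eqref{eq:torsion}, on a twisted section of $\xi^{\otimes k}$,
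\[
Z\Zb-\Zb Z=-4iD_R+2(C^R+k\kappa).
\]
Integration by parts gives \eqref{eq:i1} and \eqref{eq:i2}. Next, $D_xa=\frac12(xZa+\bar x\Zb a)$ for $x\in\xi$, so \eqref{eq:S} gives $D_{Se_1}a+iD_{Se_2}a=-i(\Zb a+\tau Za)$. Also $dB(R,e_1)+i\,dB(R,e_2)=-iC^\xi$. Hence
\[
(\Zb a)_0-\Zb(a_0)=i(\Zb a+\tau Za)-C^\xi a .
\]
Multiply by $-\bar b$, integrate by parts and take real parts to get \eqref{eq:i3}.
\end{proof}

\section{The Reeb field as a principal eigenfield.}\label{sec:3}

In this section we assume $\Ric>0$. Since $\Lambda>0$, we may define a metric
\[
\hat g=\det(\Lambda)\,g(\Lambda^{-1}\cdot\,,\cdot\,).
\]
Its Hodge star on 1-forms is $\hat\ast\eta=\ast(\Lambda\eta)$. The equation $\hat\ast d\eta=v\eta$ is therefore the same as $\curl\eta=v\Lambda\eta$, and $\alpha$ solves it with $v=1$.

\begin{theorem}\label{th:principal}
If $\Ric>0$, the least positive curl eigenvalue of $\hat g$ is $1$. Consequently, every 1-form $B$ satisfies
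\begin{equation}\label{eq:helicity}
\int\ip{B,\curl B}\leq\int\ip{\Lambda^{-1}\curl B,\curl B}.
\end{equation}
\end{theorem}

We will not apply the Bochner formula to the eigenvalue equation itself. We apply it to an auxiliary family of operators, and then trap the eigenvalue equation between two members of the family, one of them rotated.

Consider the following self-adjoint elliptic operator, acting on a function $\varphi$ and a vector field $\eta=uR+b$:
\[
\mathcal T(\varphi,\eta)=(\dv\eta,\ \curl\eta-\Lambda\eta-\nabla\varphi).
\]
By \eqref{eq:Lambda} and \eqref{eq:curl}, in components it is
\[
\mathcal T(\varphi,u,b)=\bigl(\dv b+u_0,\ \rot b-\varphi_0,\ J(b_0-\nabla^\xi u)-\nabla^\xi\varphi\bigr).
\]
Since $\dv Jb=-\rot b$ and $\rot Jb=\dv b$, it commutes with the orthogonal complex structure
\[
I(\varphi,u,b)=(-u,\varphi,Jb).
\]
For constants $m_1,m_2$ and a symmetric endomorphism $L$ of $\xi$, let $[m_1,m_2,L]$ denote the map $(\varphi,u,b)\mapsto(m_1\varphi,m_2u,Lb)$.

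\begin{lemma}\label{lem:kernel}
For $0<k\leq1$, the kernel of $\mathcal T+[0,2/k,k\Lambda]$ consists of the triples $(\varphi,0,0)$ with $\varphi$ constant.
\end{lemma}
\begin{proof}
Let $(\varphi,u,b)$ be in the kernel. Put
\[
y=u/k,\qquad Y=yR+b,\qquad G=S^Tb-\nabla^\xi y .
\]
The equations become
\[
\dv b=-ky_0,\qquad \rot b+2y=\varphi_0,\qquad \nabla^\xi\varphi=J(b_0+kG).
\]
By \eqref{eq:curl}, $\curl Y=\varphi_0R+J(b_0+G)$. A curl is $L^2$-orthogonal to a gradient, so
\begin{equation}\label{eq:orth}
0=\int\varphi_0^2+|b_0|^2+k|G|^2+(1+k)\ip{b_0,G}.
\end{equation}
To estimate the last term, note that $\nabla_RY=y_0R+b_0$, while
\[
\nabla_xY=-\ip{G,x}R+Ex,\qquad Ex=D_xb+ySx,\qquad x\in\xi .
\]
The endomorphism $E$ of $\xi$ has trace $\dv b$ and skew part $\frac12(\rot b+2y)J$. Hence $\tr E^2\geq\frac12(\dv b)^2-\frac12\varphi_0^2$. The Bochner formula gives
\begin{align*}
\int\Ric(Y,Y)&=\int(\dv Y)^2-\tr(\nabla Y\circ\nabla Y)\\
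&=\int(y_0+\dv b)^2-y_0^2+2\ip{b_0,G}-\tr E^2\\
&\leq\int\bigl(\tfrac12k^2-2k\bigr)y_0^2+2\ip{b_0,G}+\tfrac12\varphi_0^2 .
\end{align*}
The coefficient of $y_0^2$ is negative. Substituting in \eqref{eq:orth}, we find
\[
0\geq\int\frac{3-k}{4}\,\varphi_0^2+|b_0|^2+k|G|^2+\frac{1+k}{2}\Ric(Y,Y).
\]
Thus $Y=0$, and then $\nabla\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:principal}]
Let $V$ range over the vector space of smooth symmetric endomorphisms of $\mathbb R\oplus TM$. The eigenvalues of $\mathcal T+V$, with multiplicity, can be numbered as a nondecreasing sequence $\ell_j(V)$, $j\in\mathbb Z$, that depends continuously on $V$. By standard perturbation theory \cite{Kato}, each $\ell_j$ is nondecreasing in $V$, and $\ell_j(V+c)=\ell_j(V)+c$ for constants $c$.

By Lemma \ref{lem:kernel}, zero is a simple eigenvalue along the connected family $[0,2/k,k\Lambda]$. We may therefore choose the numbering so that
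\[
\ell_{-1}[0,2/k,k\Lambda]<0=\ell_0[0,2/k,k\Lambda],\qquad 0<k\leq1 .
\]
Conjugating $V$ by $e^{tI}$, $0\leq t\leq\frac\pi2$, does not change the spectrum of $\mathcal T+V$, so by continuity it changes no $\ell_j$. On $\xi$ we have $J^{-1}\Lambda J=2-\Lambda$. Hence
\begin{equation}\label{eq:lower}
\ell_0[2/k,0,k(2-\Lambda)]=0,\qquad 0<k\leq1 .
\end{equation}
For $m>0$, the kernel of $\mathcal T+[m,2,\Lambda]$ is given by $\curl\eta=\nabla\varphi$ and $\dv\eta=-m\varphi$. These equations force $\varphi=0$ and $\eta$ harmonic, so $\eta=0$ by Bochner's theorem. Thus $\ell_{-1}$, which is negative at $m=0$, cannot reach zero:
\begin{equation}\label{eq:upper}
\ell_{-1}[m,2,\Lambda]<0,\qquad m\geq0 .
\end{equation}

Now fix $v\in(0,1)$ and set $V_m=[m,2(1-v),(1-v)\Lambda]$. Because $\Lambda>0$, there are small $c,k>0$ such that for all large $m$
\[
[2/k,0,k(2-\Lambda)]+c\ \leq\ V_m\ \leq\ [m+c,2,\Lambda]-c .
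\]
By \eqref{eq:lower} and \eqref{eq:upper}, $\ell_0(V_m)\geq c$ and $\ell_{-1}(V_m)<-c$. So $\mathcal T+V_m$ has no spectrum in $(-c,c)$. If $\curl\eta=v\Lambda\eta$, then
\[
(\mathcal T+V_m)\bigl(-\tfrac1m\dv\eta,\ \eta\bigr)=\bigl(0,\ \tfrac1m\nabla\dv\eta\bigr),
\]
whence $c\|\eta\|_{L^2}\leq\frac1m\|\nabla\dv\eta\|_{L^2}$. Letting $m\to\infty$ gives $\eta=0$.

Every curl eigenvalue $v$ of $\hat g$ therefore satisfies $v\leq v^2$. The two sides of \eqref{eq:helicity} are $\int B\wedge dB$ and the squared $L^2(\hat g)$-norm of $dB$. The inequality follows on expanding the $\hat g$-coexact part of $B$ in eigenforms.
\end{proof}

\section{A Seiberg--Witten functional and its critical points.}\label{sec:4}

In this section and the next, $M=S^3$ and $\Ric>0$.

\begin{definition}\label{def:data}
Let $s\in(0,1]$, $\rho\in[0,1]$ and $p$ be constants, and let $m$ be a smooth real function. Define a function $\nu$ and a symmetric endomorphism $\Gamma$ of $TM$ by
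\[
\nu=2p-1-\rho^2\lambda^2,\qquad \Gamma R=2R,\qquad \Gamma x=s^2(px+\rho\tau\bar x)\quad(x\in\xi).
\]
The data $(s,p,\rho,m)$ are \emph{admissible} if $\nu>0$ and $\Gamma<2\Lambda$ everywhere. They are \emph{positive} if in addition $s=1$, $m=\frac12\bigl(1-\rho(2-\rho)\lambda^2\bigr)$, and everywhere
\begin{equation}\label{eq:Theta}
\Theta:=\kappa+\frac{3-2p-(2-\rho)^2\lambda^2}{2}-\frac{\rho^2|w|^2}{2\nu}>0 .
\end{equation}
\end{definition}

For admissible data $\Gamma>0$, because $p>0$ and $p^2-\rho^2\lambda^2\geq\nu$. So $\Gamma^{-1}>\frac12\Lambda^{-1}$, and Theorem \ref{th:principal} provides $\delta_1>0$ such that
\begin{equation}\label{eq:gap}
\int\ip{\Gamma^{-1}C,C}-\tfrac12\ip{B,C}\ \geq\ \delta_1\int|C|^2,\qquad C=\curl B .
\end{equation}

Let $B$ be a real 1-form, $\Phi=(a,b)$ a section of $\mathbb C\oplus\xi$, and $r\in\mathbb R$. With derivatives twisted by $B$, set
\begin{align*}
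\cQ_B(\Phi)&=\int\im(\bar aa_0)-\im(\bar bb_0)+s\im\bigl(\bar b(p\Zb a+\rho\tau Za)\bigr)+m|b|^2,\\
\cA_r(B,\Phi)&=\cQ_B(\Phi)+\int r\ip{B,R}-\tfrac12\ip{B,C}.
\end{align*}
Both are invariant under the gauge transformations $(B,\Phi)\mapsto(B+df,e^{if}\Phi)$. The Hermitian form $\cQ_B$ is that of the self-adjoint elliptic operator
\[
\cD_B\Phi=\Bigl(-ia_0-\tfrac{is}2\bigl(pZb+\rho\Zb(\bar\tau b)\bigr),\ \ ib_0-\tfrac{is}2\bigl(p\Zb a+\rho\tau Za\bigr)+mb\Bigr).
\]
The derivative of $\cQ_B(\Phi)$ with respect to $B$, in the direction $\dot B$, is $-\frac12\int\ip{\dot B,\Gamma\eta}$, where
\[
\eta=\eta(\Phi)=(|a|^2-|b|^2)R+\tfrac2s\,\bar ab .
\]
Thus the critical points of $\cA_r$ are the solutions of
\begin{gather}
2a_0=-s\bigl(pZb+\rho\bar\tau\Zb b+\rho\,\overline{Z\tau}\,b\bigr),\qquad
2b_0=s\bigl(p\Zb a+\rho\tau Za\bigr)+2imb,\label{eq:dirac}\\
\eta-rR=-2\Gamma^{-1}C.\label{eq:curvature}
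\end{gather}
A critical point is \emph{reducible} if $\Phi=0$. Up to gauge there is exactly one, namely $B=r\alpha/2$. For $r>0$ there is also the \emph{canonical solution}
\[
\can_r:\qquad B=0,\quad a=\sqrt r,\quad b=0 .
\]

\begin{lemma}\label{lem:identity}
There is a pointwise quadratic form $P$ in the variables $(Da,Db,b)$, with coefficients independent of $B$, such that every $(B,\Phi)$ satisfies
\begin{equation}\label{eq:identity}
\int\ip{C,\eta}+2\cQ_B(\Phi)=\int P .
\end{equation}
For admissible data there are constants $\delta_2>0$ and $K\geq0$ such that
\begin{equation}\label{eq:Pbound}
P\geq\delta_2\bigl(|Da|^2+|Db|^2+|b|^2\bigr)-K|b|^2
\end{equation}
whenever the variables obey the two linear relations \eqref{eq:dirac}. For positive data we may take $K=0$.
\end{lemma}
\begin{proof}
Add \eqref{eq:i1}, \eqref{eq:i2} and \eqref{eq:i3} with the weights $\frac12$, $-\frac12$ and $\frac2s$. This gives \eqref{eq:identity} with
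\begin{align*}
P={}&\tfrac12\bigl(|Za|^2-|\Zb a|^2+|\Zb b|^2-|Zb|^2\bigr)+\tfrac2s\re\bigl(\overline{b_0}\,\Zb a-\overline{Zb}\,a_0\bigr)\\
&+2\im\Bigl(\bar b\bigl[(sp-\tfrac1s)\Zb a+(s\rho-\tfrac1s)\tau Za\bigr]\Bigr)+(\kappa+2m)|b|^2 .
\end{align*}
Eliminating $a_0$ and $b_0$ by \eqref{eq:dirac}, we obtain
\begin{align*}
P={}&\tfrac12|Za+\rho\bar\tau\Zb a|^2+\tfrac\nu2|\Zb a|^2+\tfrac12|\Zb b+\rho\tau Zb|^2+\tfrac\nu2|Zb|^2\\
&+2\im\Bigl(\bar b\bigl[(sp+\tfrac{m-1}s)\Zb a+(s\rho-\tfrac1s)\tau Za\bigr]\Bigr)\\
&+\rho\re\bigl(\bar b\,(Z\tau)\,Zb\bigr)+(\kappa+2m)|b|^2 .
\end{align*}
The first line is positive definite in $Za,\Zb a,Zb,\Zb b$, and every other term contains a factor $b$ or $\bar b$. Since \eqref{eq:dirac} bounds $a_0$ and $b_0$ by the other variables, \eqref{eq:Pbound} follows.

For positive data, the choice of $m$ gives $p+m-1+\rho(1-\rho)\lambda^2=\nu/2$. The expression in square brackets is then $\frac\nu2\Zb a-(1-\rho)\tau(Za+\rho\bar\tau\Zb a)$. Completing squares and using $|Z\tau|=|w|$, we get
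\begin{align*}
P={}&\tfrac12\bigl|Za+\rho\bar\tau\Zb a-2i(1-\rho)\bar\tau b\bigr|^2+\tfrac\nu2|\Zb a+ib|^2\\
&+\tfrac12|\Zb b+\rho\tau Zb|^2+\tfrac\nu2\bigl|Zb+\tfrac\rho\nu\,\overline{Z\tau}\,b\bigr|^2\\
&+\Bigl(\kappa+2m-2(1-\rho)^2\lambda^2-\frac\nu2-\frac{\rho^2|w|^2}{2\nu}\Bigr)|b|^2 .
\end{align*}
The last coefficient equals $\Theta$, so $P$ is positive definite.
\end{proof}

\begin{proposition}\label{prop:minimum}
Suppose that the data are positive and $r>0$, or that they range over a compact family of admissible data and $r$ is sufficiently large. Then $\cA_r(\can_r)=0$, and every critical point not gauge equivalent to $\can_r$ has $\cA_r>0$. Moreover, $\can_r$ is nondegenerate modulo gauge.
\end{proposition}
\begin{proof}
At a critical point $\cQ_B(\Phi)=0$. Equations \eqref{eq:curvature} and \eqref{eq:identity} then give
\begin{equation}\label{eq:energy}
r\int\ip{C,R}=\int P+2\ip{\Gamma^{-1}C,C}.
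\end{equation}
Since $\curl R=2R$, we have $\int\ip{B,R}=\frac12\int\ip{C,R}$. The critical value is therefore
\begin{equation}\label{eq:value}
\cA_r=\int\tfrac12P+\ip{\Gamma^{-1}C,C}-\tfrac12\ip{B,C}.
\end{equation}
As $s\leq1$,
\[
|2\Gamma^{-1}C|^2=|\eta-rR|^2\geq(|a|^2+|b|^2-r)^2+4r|b|^2\geq4r|b|^2 .
\]
So for large $r$ the term $K|b|^2$ of \eqref{eq:Pbound} is at most $\delta_1|C|^2$. For positive data this term is absent. In both cases \eqref{eq:gap} and \eqref{eq:value} yield
\[
2\cA_r\geq\int\delta_2\bigl(|Da|^2+|Db|^2+|b|^2\bigr)+\delta_1|C|^2 .
\]
If the right side vanishes, then $b=0$, $a$ is parallel, and $|a|^2=r$ by \eqref{eq:curvature}. Such a solution is gauge equivalent to $\can_r$.

Now let $(\dot B,\dot a,\dot b)$ be in the kernel of the Hessian at $\can_r$, and consider the line $\can_r+t(\dot B,\dot a,\dot b)$. Along it,
\[
(Da,Db,b)=t(\mathbf a,D\dot b,\dot b)+O(t^2),\qquad \mathbf a=d\dot a-i\sqrt r\,\dot B .
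\]
The linearized equations say that $(\mathbf a,D\dot b,\dot b)$ obeys the relations \eqref{eq:dirac}, and that $\dot\eta=-2\Gamma^{-1}\dot C$. The coefficient of $t^2$ in $\cA_r$ is zero, so the coefficient of $t^2$ in $\cQ$ is $\frac12\int\ip{\dot B,\dot C}$. Comparing coefficients of $t^2$ in \eqref{eq:identity} gives
\[
0=\int\tfrac12P(\mathbf a,D\dot b,\dot b)+\ip{\Gamma^{-1}\dot C,\dot C}-\tfrac12\ip{\dot B,\dot C}.
\]
Since $|\dot\eta|^2\geq4r|\dot b|^2$, the preceding estimate applies again. It shows that $\mathbf a$, $\dot b$ and $\dot C$ vanish. Then $\dot\eta=0$, so $\dot a=i\sqrt r f$ with $f$ real, and $\dot B=df$. This is an infinitesimal gauge transformation.
\end{proof}

For small $r$ all critical points can be listed.

\begin{proposition}\label{prop:small}
Let the data be positive. Then $\ker\cD_0$ is spanned by $(1,0)$. For small $|r|$, the operator $\cD_{r\alpha/2}$ has exactly one eigenvalue near zero, and it equals $-r/2+O(r^2)$. For small $r<0$ there is no irreducible critical point. For small $r>0$ the only one, up to gauge, is $\can_r$.
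\end{proposition}
\begin{proof}
If $\cD_0\Phi=0$, then $\int P=0$ by \eqref{eq:identity}. So $b=0$ and $a$ is constant. For $B$ small in $W^{1,2}$, the operator $\cD_B$ thus has a single eigenvalue $e(B)$ near zero. It is simple, and has an eigenvector $\Phi_B$ depending smoothly on $B$, with $\Phi_0=(1,0)$. The first variation of $\cQ$ gives
\[
de_0(\dot B)=-\frac1{\Vol(M)}\int\ip{\dot B,R},
\]
which proves the second assertion.

Let $(B,\Phi)$ be an irreducible critical point, in the gauge $\dv B=0$. Since $P\geq0$, equation \eqref{eq:energy} gives $\|C\|_{L^2}=O(|r|)$, hence $\|B\|_{W^{1,2}}=O(|r|)$. Since $|\eta|=|\Phi|^2$, equation \eqref{eq:curvature} gives $\|\Phi\|_{L^4}^2=O(|r|)$. So, up to a constant phase, $\Phi=\sqrt u\,\Phi_B$ with $0<u=O(|r|)$, and
\[
F(B,u):=\bigl(\curl B+\tfrac u2\,\Pi\,\Gamma\eta(\Phi_B),\ e(B)\bigr)=(rR,0).
\]
Here $\Pi$ is the $L^2$-projection onto divergence free fields. The derivative of $F$ at the origin is
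\[
(\dot B,\dot u)\mapsto\bigl(\curl\dot B+\dot uR,\ de_0(\dot B)\bigr).
\]
It is invertible, because $\curl:W^{1,2}\to L^2$ is invertible on divergence free fields and $de_0(\alpha)\neq0$. Also $F(0,r)=(rR,0)$. By the inverse function theorem, $(B,u)=(0,r)$. This requires $r>0$, and the solution is $\can_r$.
\end{proof}

\section{Floer cohomology and the canonical solution.}\label{sec:5}

We first recall what we need from Kronheimer and Mrowka \cite{KM}; see also the summary in \cite[\S2]{HT}. Coefficients are in $\mathbb Z/2$. Take a metric $g'$ on $S^3$, an exact 2-form $\zeta$, a real function $h$ and a reference spin$^c$ connection $A_0$. The perturbed Chern--Simons--Dirac functional is
\begin{equation}\label{eq:CSD}
\begin{aligned}
\cL(A,\Psi)={}&-\frac18\int(A^t-A_0^t)\wedge(F_{A^t}+F_{A_0^t}-2i\zeta)\\
&+\frac12\int\ip{(\mathsf D_A+h)\Psi,\Psi}\,d\mathrm{vol}_{g'},
\end{aligned}
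\end{equation}
where $\mathsf D_A$ is the Dirac operator and $A^t$ is the determinant connection. Multiplication by $h$ is bounded on every Sobolev space, so this term is a tame perturbation in the sense of \cite[\S10.5]{KM}. After a further arbitrarily small generic perturbation, $\cL$ defines a cochain complex with the following properties.

\begin{itemize}
\item[(F1)] The generators are the irreducible critical points modulo gauge, and the negative eigenvalues of the perturbed Dirac operator at the reducible critical point. Consecutive eigenvalues give generators whose degrees form an arithmetic progression of step two. Under a deformation, the degrees attached to eigenvalues that stay negative do not change.
\item[(F2)] A generator $y$ occurs in the coboundary of $x$ only if there is a possibly broken downward gradient trajectory from $y$ to $x$.
\item[(F3)] Interpolating between two choices of data over $\mathbb R\times S^3$ defines a continuation map, which counts possibly broken solutions in the same direction. It induces an isomorphism on the cohomology $\widehat{HM}{}^*(S^3)$.
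\end{itemize}

We also use the compactness theorems of \cite[\S\S10.7, 24.5]{KM}. For converging data, critical points subconverge modulo gauge. So do solutions on a finite cylinder, on interior domains, provided the drop of $\cL$ across the cylinder is bounded above.

The link with contact topology is the next theorem. Let $\alpha'$ be a contact form on $S^3$ whose Reeb orbits are nondegenerate. Let $g'$ be the compatible metric with $\ast d\alpha'=2\alpha'$ determined by a generic complex structure on $\xi=\ker\alpha'$. The spinor bundle is $\mathbb C\oplus\xi$, and there is a unique spin$^c$ connection $A_0$ with $\mathsf D_{A_0}(1,0)=0$. \emph{Taubes's functional} is \eqref{eq:CSD} with $h=0$ and $\zeta=-r'd\alpha'-iF_{A_0^t}$. Its canonical solution is $(A_0,\sqrt{2r'}\,(1,0))$.

\begin{theorem}[\cite{T10,HT,Wendl}]\label{th:taubes}
If $\xi$ is overtwisted and $r'$ is sufficiently large, then for small generic perturbations the canonical solution of Taubes's functional represents zero in $\widehat{HM}{}^*(S^3)$.
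\end{theorem}

Indeed, fix $L>0$ below the least Reeb period. For large $r'$ the canonical solution is the only generator of energy less than $2\pi L$. Under Taubes's isomorphism \cite{T10}, in its filtered form \cite[\S3]{HT}, its class corresponds to the class of the empty orbit set in embedded contact homology. That class vanishes for overtwisted structures by \cite[Theorems 2 and 3]{Wendl}. The argument for this goes back to Eliashberg's appendix to \cite{Yau}.

\begin{lemma}\label{lem:dictionary}
For admissible data, $-\cA_r$ has the form \eqref{eq:CSD}, with $g',A_0,\zeta,h$ depending smoothly on the data and on $r$. If $\rho=0$, there is a function $m_T$, independent of $r$, such that for $m=m_T$ it is Taubes's functional for $\alpha'=c\alpha$, the complex structure $J$, and $r'=r/c$. Here $c=s^2p^2/4$.
\end{lemma}
\begin{proof}
The symbol of $-c^{-1}\cD_B$ sends the covector $x_0\alpha+x$, $x\in\xi$, to
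\[
\frac ic\begin{pmatrix}x_0&\bar y\\ y&-x_0\end{pmatrix},\qquad y=\frac s2(px+\rho\tau\bar x).
\]
This is Clifford multiplication for the metric $g'$ in which that covector has squared length $(x_0^2+|y|^2)/c^2$. The product of the matrices of an oriented orthonormal coframe is the identity, as in \cite{KM}.

Write $d\mathrm{vol}_g=f\,d\mathrm{vol}_{g'}$. The operator $-c^{-1}f^{1/2}\cD_0f^{-1/2}$ has the same symbol and is self-adjoint for $g'$. So it differs from a spin$^c$ Dirac operator by a Hermitian endomorphism. The traceless part of this endomorphism can be absorbed in the connection. The operator is therefore $\mathsf D_{A_0}+h$ for a unique $A_0$ and a real function $h$. Now put
\[
A=A_0-iB,\qquad \Psi=\sqrt{2cf}\,\Phi,\qquad \zeta=-r\,d\alpha-iF_{A_0^t}.
\]
Then $\cL=\frac12\int B\wedge dB-\frac r2\int B\wedge d\alpha-\cQ_B(\Phi)=-\cA_r$.

If $\rho=0$, then $g'=c^2\alpha^2+c\,g|_\xi$, which is the compatible metric of $c\alpha$ and $J$. Taubes's Dirac operator and ours are self-adjoint, have the same symbol, and both kill $(1,0)$. They differ only by a real function acting on the component $b$, and a suitable choice of $m$ removes the difference.
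\end{proof}

Suppose that the conclusion of Proposition \ref{prop:minimum} holds. Then $\can_r$ persists under small perturbations, and is the generator with the greatest value of $\cL=-\cA_r$. By (F2) it is a cocycle. We denote its class by $[\can_r]$.

\begin{lemma}\label{lem:continuation}
Consider a smooth path of admissible data and values $r>0$, parametrized by $t\in[0,1]$, along which the conclusion of Proposition \ref{prop:minimum} holds. If $[\can_r]\neq0$ at one end, then $[\can_r]\neq0$ at the other.
\end{lemma}
\begin{proof}
There is $\varepsilon>0$ such that, for all $t$, every critical point other than $\can_r$ has $\cL<-4\varepsilon$. Otherwise, by compactness, a sequence of such points would converge to a critical point with $\cL=0$. That point is a canonical solution, and this contradicts its nondegeneracy. After a small perturbation, the canonical generator has $\cL>-\varepsilon$ and all other generators have $\cL<-3\varepsilon$.

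Fix $t_*$. We claim that for $t,t'$ near $t_*$ and small perturbations, the continuation map sends the canonical generator to a multiple of the canonical generator. Here the data are interpolated over $[0,1]\times S^3$. If the claim fails, there are $t_n,t_n'\to t_*$, perturbations tending to zero, and broken solutions that begin at a level $\cL<-3\varepsilon$ and end at a level $\cL>-\varepsilon$. The functional is nonincreasing wherever the data are constant. So it increases by at least $2\varepsilon$ across $[-1,2]\times S^3$, and also across $[-2,3]\times S^3$. In particular its drop across the larger cylinder is bounded above. A subsequence then converges on $[-1,2]\times S^3$ to a downward gradient trajectory for the data at $t_*$, along which $\cL$ increases. This is impossible, and the claim follows.

By (F3), the vanishing of $[\can_r]$ is therefore independent of the small perturbation and locally constant in $t$.
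\end{proof}

\begin{lemma}\label{lem:start}
For positive data and small $r>0$, we have $[\can_r]\neq0$.
\end{lemma}
\begin{proof}
We compare the complexes for the parameters $-r$ and $r$, using Proposition \ref{prop:small}. The operator $\mathsf D_A+h$ is conjugate to $-c^{-1}\cD_B$. At the reducible, its small eigenvalue is thus negative for the parameter $-r$ and positive for the parameter $r$. No other eigenvalue changes sign between them.

For the parameter $-r$ there is no irreducible generator. By (F1) all degrees have the same parity, so the coboundary vanishes. In particular the cohomology is nonzero in the degree $d$ of the generator given by the small eigenvalue. For the parameter $r$ this generator is absent. The other reducible generators keep their degrees, none of which is $d$. The only remaining generator is $\can_r$. Since the cohomology in degree $d$ is still nonzero, $\can_r$ represents a nonzero class.
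\end{proof}

\section{Proof of the Main Theorem.}\label{sec:6}

We first give a criterion with two free constants, and then choose the constants.

\begin{theorem}[Main Theorem (version 1)]\label{th:main1}
\
\begin{itemize}
\item[\rm(A)] Let $M$ be a closed connected 3-manifold with a contact form $\alpha$ and a compatible metric of positive Ricci curvature.
\end{itemize}
Normalize $\mu=2$. Suppose there are constants $p$ and $\rho\in[0,1]$ such that, everywhere on $M$,
\begin{equation}\label{eq:criterion}
\nu=2p-1-\rho^2\lambda^2>0,\qquad \Theta>0,\qquad p+(2-\rho)\lambda<2,
\end{equation}
with $\Theta$ as in \eqref{eq:Theta}. Then $\xi=\ker\alpha$ is universally tight, and the universal cover of $(M,\xi)$ is contactomorphic to $(S^3,\xi_{\rm std})$.
\end{theorem}
\begin{proof}
By Hamilton's theorem \cite{Ham} the universal cover is $S^3$, and the hypotheses lift to it. So we assume $M=S^3$. By \cite{El92} it suffices to prove that $\xi$ is tight. The metric is determined by $\alpha$ and $J$, and the hypotheses are open conditions on this pair. Keeping $\xi$ fixed, we may thus assume that $\alpha$ is nondegenerate and $J$ is generic.

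Take $s=1$ and $m=\frac12(1-\rho(2-\rho)\lambda^2)$. On $\xi$ the eigenvalues of $2\Lambda-\Gamma$ are $2-p\pm(2-\rho)\lambda$, and on $R$ the eigenvalue is $2$. So \eqref{eq:criterion} says that these data are positive.

Choose $s_0\in(0,1]$ with $s_0^2(p+1)<2(1-\max\lambda)$, and deform the data in two steps. First decrease $s$ from $1$ to $s_0$. Then move $\rho$ linearly to $0$, and $m$ linearly to the function $m_T$ of Lemma \ref{lem:dictionary}. The function $\nu$ does not decrease, and $\Gamma<2\Lambda$ throughout. This is therefore a compact family of admissible data. Fix $r_1$ so large that Proposition \ref{prop:minimum} applies to the whole family, and that $r_1/c$ is large enough for Theorem \ref{th:taubes} at its endpoint.

For the initial data, $[\can_r]\neq0$ when $r>0$ is small, by Lemma \ref{lem:start}. Increase $r$ to $r_1$, and then carry out the two steps above with $r=r_1$. The conclusion of Proposition \ref{prop:minimum} holds along the entire path. By Lemma \ref{lem:continuation}, the canonical solution of Taubes's functional represents a nonzero class. By Theorem \ref{th:taubes}, $\xi$ is tight.
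\end{proof}

\begin{theorem}[Main Theorem (version 2)]\label{th:main2}
Assume {\rm(A)}, with $\ast d\alpha=\mu\alpha$, and let $w$ be the component of $\Ric(R)$ orthogonal to $R$. Suppose that one of the following conditions holds.
\begin{itemize}
\item[\rm(B)] Everywhere on $M$,
\[
4|w|^2<\Ric(R,R)\bigl(2\Scal-\Ric(R,R)\bigr).
\]
\item[\rm(C)] The Ricci curvature of the Reeb field satisfies
\[
\max_M\frac{\mu^2}{\Ric(R,R)}-\min_M\frac{\mu^2}{\Ric(R,R)}\leq4 .
\]
\end{itemize}
Then $\xi$ is universally tight, and the universal cover of $(M,\xi)$ is $(S^3,\xi_{\rm std})$.
\end{theorem}
\begin{proof}
Both conditions are scale invariant, so let $\mu=2$. We verify \eqref{eq:criterion}.

Under (B) take $p=\rho=1$. Then $\nu=N>0$ and $1+\lambda<2$. By Lemma \ref{lem:curv},
\[
8N\Theta=8N\kappa+4N^2-4|w|^2=\Ric(R,R)\bigl(2\Scal-\Ric(R,R)\bigr)-4|w|^2>0 .
\]

Under (C) let $N_-$ and $N_+$ be the minimum and maximum of $N$. Put
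\[
x=1-N_-=\max\lambda^2,\qquad y=1+N_+ ,
\]
so that $0\leq x<1<y$. Condition (C) reads $1/N_--1/N_+\leq2$, which is equivalent to $2xy\leq x+y$. Choose
\[
\rho=\frac{2x}{x+y}\in[0,1),\qquad p=\frac{3-(2-\rho)^2x}{2}.
\]
Then $(2-\rho)^2x+\rho^2y=4xy/(x+y)\leq2$, and hence
\[
\nu=2-(2-\rho)^2x-\rho^2\lambda^2\geq\rho^2(y-\lambda^2)\geq2\rho^2N .
\]
If $\rho=0$, then $x=0$ and $\nu=2$. So $\nu>0$ in all cases. The middle term of \eqref{eq:Theta} is nonnegative, so Lemma \ref{lem:curv} gives
\[
\Theta\geq\kappa-\frac{|w|^2}{4N}>0 .
\]
Finally, with $z=(2-\rho)\sqrt x$,
\[
p+(2-\rho)\lambda\leq\frac{3-z^2}{2}+z=2-\frac{(1-z)^2}{2}\leq2 .
\]
Decreasing $p$ slightly makes this inequality strict and preserves the other two.
\end{proof}

\section{Conclusions.}\label{sec:7}

Condition (B) follows from a hypothesis on the metric alone. This gives a contact sphere theorem for Ricci pinching.

\begin{corollary}\label{cor:pinching}
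Let $(M,\xi)$ be a closed connected contact 3-manifold with a compatible metric. Suppose that at every point the Ricci eigenvalues $\sigma_1\leq\sigma_2\leq\sigma_3$ are positive and satisfy
\begin{equation}\label{eq:pinching}
(\sigma_1-\sigma_2+\sigma_3)^2<12\,\sigma_1\sigma_3 .
\end{equation}
Then the universal cover of $(M,\xi)$ is $(S^3,\xi_{\rm std})$. In particular, this holds if $\sigma_1>\frac1{12}\sigma_3>0$ at every point.
\end{corollary}
\begin{proof}
Put $t=\Ric(R,R)$. Evaluating the inequality $(\Ric-\sigma_1)(\Ric-\sigma_3)\leq0$ on $R$ gives $|w|^2\leq(t-\sigma_1)(\sigma_3-t)$. Therefore
\[
t(2\Scal-t)-4|w|^2\geq3t^2-2(\sigma_1-\sigma_2+\sigma_3)\,t+4\sigma_1\sigma_3 .
\]
By \eqref{eq:pinching} the right side has negative discriminant, so (B) holds. The last assertion follows from $0<\sigma_1-\sigma_2+\sigma_3\leq\sigma_3$.
\end{proof}

Positive sectional curvature means $\sigma_3<\sigma_1+\sigma_2$. Then $\sigma_1-\sigma_2+\sigma_3<2\sigma_1$, and \eqref{eq:pinching} holds. So the sphere theorems of \cite{EKM,GH} are special cases of Corollary \ref{cor:pinching}.

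In the next corollary the ratio $\sigma_1/\sigma_3$ may be arbitrarily small.

\begin{corollary}\label{cor:reeb}
Assume {\rm(A)}. Then the universal cover of $(M,\xi)$ is $(S^3,\xi_{\rm std})$ in each of the following cases: $\Ric(R,R)\geq\mu^2/6$ everywhere; $\Ric(R,R)$ is constant; $R$ is everywhere an eigenvector of $\Ric$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:curv}, $\Ric(R,R)\leq\mu^2/2$. In the first case $\mu^2/\Ric(R,R)$ thus takes values in $[2,6]$, and (C) holds. It also holds in the second case. In the third case $w=0$, and (B) holds.
\end{proof}

The Berger spheres illustrate the range of these results. With $\mu=2$ they have $\tau=0$ and Ricci eigenvalues $2,\kappa,\kappa$, where $\kappa>-2$ is a constant, and $K(\xi)=\kappa-1$. For $0<\kappa<1$ the contact planes are negatively curved, yet Corollary \ref{cor:reeb} applies. It also applies to all nearby compatible pairs $(\alpha,g)$, which in general have no symmetry. The same family shows that the curvature assumption in Theorem \ref{th:principal} is sharp. Left-invariant sections of $\xi$ satisfy $\curl\eta=(1+\kappa/2)\Lambda\eta$, and this eigenvalue enters $(0,1)$ as soon as $\kappa<0$.

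We end with what remains open. Theorem \ref{th:principal} needs only $\Ric>0$, and the extra hypotheses serve only to produce positive data. Positive Ricci curvature gives $|w|^2<4N\kappa$, whereas (B) asks for $|w|^2<2N\kappa+N^2$. The choice $\rho=1$, $p=1+N/2$ would close this gap. However, a nonconstant $p$ brings $\nabla N$ into Lemma \ref{lem:identity}, and the Ricci tensor does not bound $\nabla N$ pointwise.

\begin{question}
Can an overtwisted contact structure on $S^3$ have a compatible metric of positive Ricci curvature? Such a metric must have a point where $\Ric(R,R)<\mu^2/6$, and a point where $\sigma_1\leq\frac1{12}\sigma_3$.
\end{question}

\end{document}
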